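# The topological classification of almost zero-dimensional Polish groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every almost zero-dimensional Polish group is zero-dimensional, homeomorphic to complete Erdős space $\mathfrak E_c$, or homeomorphic to $\mathfrak E_c^\omega$. As a consequence, the homeomorphism groups of the Sierpiński carpet and of all universal Menger continua are homeomorphic to $\mathfrak E_c^\omega$.

## 1. Introduction

All spaces are separable and metrizable. A *C-set* is an intersection of clopen sets. A space is *almost zero-dimensional* (AZD) if every point has a neighbourhood basis of C-sets. The basic complete example of positive dimension is Erdős's space [11]
$$\mathfrak E_c=\{x\in\ell^2: x_i\in\{0,1,\tfrac12,\tfrac13,\dots\}\text{ for all }i\}.$$
Write $\mathcal H(X)$ for the homeomorphism group of a compactum $X$, with the uniform topology.

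### Previous results

Oversteegen and Tymchatyn [13] proved that AZD spaces have dimension at most one, and that the homeomorphism groups of the Sierpiński carpets and Menger continua are AZD. Dijkstra [3], replacing an inadequate argument of Brechner [2], proved that these groups have dimension exactly one.

Kawamura, Oversteegen and Tymchatyn [12] identified several natural spaces with $\mathfrak E_c$. Dijkstra, van Mill and Steprāns [8] then showed that $\mathfrak E_c\not\approx\mathfrak E_c^\omega$, because only the latter contains arbitrarily small nonempty closed sets that are nowhere zero-dimensional. The same invariant distinguishes the homeomorphism groups above from $\mathfrak E_c$. Dijkstra [4] characterized $\mathfrak E_c^\omega$. The subgroups preserving a suitable countable dense set were identified with rational Erdős space in [7, 9]. To my knowledge, the topological type of the full homeomorphism groups has remained unknown.

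Classification theorems were known for special classes of abelian groups.

- Nondiscrete, weakly closed, line-free subgroups of separable reflexive Banach spaces are homeomorphic to $\mathfrak E_c$ (Dobrowolski, Grabowski and Kawamura [10]).
- Polishable $F_\sigma$ ideals, in their Polish topology, are zero-dimensional or homeomorphic to $\mathfrak E_c$ (Dijkstra and van Mill [6], answering a question of Todorčević).

### New results

**Theorem A.** *Every almost zero-dimensional Polish group is homeomorphic to exactly one of the following:*
$$\text{a countable discrete space},\quad 2^\omega,\quad \omega\times2^\omega,\quad \omega^\omega,\quad \mathfrak E_c,\quad \mathfrak E_c^\omega .$$
*The last case occurs if and only if every neighbourhood of the identity contains a nonempty closed set that is nowhere zero-dimensional.*

**Theorem B.** *Let $X$ be the Sierpiński carpet, the Menger curve, or any compact Menger manifold of dimension $n\ge1$. Then $\mathcal H(X)\approx\mathfrak E_c^\omega$. The same holds for the $n$-dimensional Sierpiński carpet in $\mathbb R^{n+1}$, for $n\ge 1$, $n\ne3$.*

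The restriction $n\neq3$ comes only from the result we quote from [3, 9].

**Corollary C.** *Every Polishable ideal on $\omega$, in its Polish topology, is zero-dimensional or homeomorphic to $\mathfrak E_c$ or $\mathfrak E_c^\omega$.*

We describe the group by a tree of pointed clopen partitions and show that convergence in the group is governed by one, or by countably many, sums of weights along the tree. The main tool is a way of moving continuously, for an unlimited time, inside a small set while obeying arbitrary clopen constraints (Lemma 4.1). It rests on a theorem of Dijkstra and Lipham [5].

## 2. C-sets

Let $X$ be an AZD space with a compatible metric $\rho$. Fix C-sets $V_0,V_1,\dots$ that include a neighbourhood basis at every point. Write $[A]$ for the smallest C-set containing $A$. Thus $p\in[A]$ if and only if every clopen neighbourhood of $p$ meets $A$. Singletons are C-sets.

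**Theorem 2.1** (Dijkstra–Lipham [5, Theorem 4.4]). *In an AZD space, a closed set that is a countable union of C-sets is a C-set.*

**Lemma 2.2.** *For $\Gamma\subset X$ and $\eta>0$ there is an ordinal-valued rank on $[\Gamma]$ with the following property. Each $p\in[\Gamma]\setminus\Gamma$ lies in $[A]$ for some set $A\subset[\Gamma]$ of points of smaller rank with $\operatorname{diam}[A]\le\eta$.*

*Proof.* Let $J=\{j:\operatorname{diam}V_j\le\eta\}$. Put $\Gamma^0=\Gamma$ and, for $\xi>0$,
$$\Gamma^\xi=\bigcup_{j\in J}\Big[V_j\cap\bigcup_{\zeta<\xi}\Gamma^\zeta\Big].$$
These subsets of $[\Gamma]$ increase, so they stabilize at a set $F=\bigcup_{j\in J}[V_j\cap F]$. The interiors of the $V_j$, $j\in J$, cover $X$, so $F$ is closed. By Theorem 2.1, $F=[\Gamma]$. Let the rank of $p$ be the least $\xi$ with $p\in\Gamma^\xi$. ∎

**Lemma 2.3.** *(a) Given a clopen neighbourhood $N(p)$ of each $p\in X$, there is a countable clopen partition of $X$ in which each member $D$ contains a point $p$ with $D\subset N(p)$.*

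*(b) If $Z\subset X$ is closed and discrete, there is a countable clopen partition of $X$ in which each member contains at most one point of $Z$.*

*Proof.* (a) We use a standard greedy argument. Take a countable base $(B_j)$ and choose $j(p)$ with $p\in B_{j(p)}\subset N(p)$. At stage $j$, if some point $p$ with $j(p)=j$ is still uncovered, choose one and add the member $N(p)$ minus the earlier members. Every $p$ is covered by the end of stage $j(p)$.

(b) By Theorem 2.1, $Z\setminus\{p\}$ is a C-set. Choose $N(p)$ disjoint from it and apply (a). ∎

A clopen neighbourhood $D$ of $p$ is *$n$-adapted to $p$* if each $V_j$, $j\le n$, that meets $D$ contains $p$. Such neighbourhoods exist, and smaller clopen neighbourhoods of $p$ remain $n$-adapted.

## 3. Trees and model spaces

### Combs

Trees are rooted, and each node has countably many children. We write $s\le t$ when $t$ extends $s$.

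A *comb* is a subtree $T$ containing an infinite branch $b=(b_0<b_1<\cdots)$ such that $T_M=\{t\in T:t\ge b_M\}$ is cofinite in $T$ for every $M$. A function *converges on $T$*, or is *Cauchy on $T$*, if it does so along the cofinite filter.

A nondecreasing real function $f$ converges on $T$ exactly when
$$\sup_{t\in T_M}\big(f(t)-f(b_M)\big)\to0.$$
Hence if a sum of nondecreasing functions converges on $T$, so does each summand.

### Variation

Let $p$ map a tree to a metric space $(Y,d)$, and let $\delta>0$. Define the *$\delta$-stops* of $p$ recursively. The root is a stop. Any other node $t$ is a stop if $d(p(s),p(t))\ge\delta$, where $s$ is the last stop strictly before $t$.

Let $s_0<\dots<s_l\le t$ be the stops up to $t$, and put $s_{l+1}=t$. For a function $e\geq 0$ with $e(s,s)=0$, the expression
$$\sum_{j=0}^l\ \max_{s_j\le s\le s_{j+1}}e(s_j,s)\tag{1}$$
is a nondecreasing function of $t$. When $e(s,s')=d(p(s),p(s'))$, we denote it by $\operatorname{var}_\delta p(t)$.

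**Lemma 3.1.** *Let $\delta_n\to0$. Then $p$ is Cauchy on a comb $T$ if and only if every $\operatorname{var}_{\delta_n}p$ converges on $T$.*

*Proof.* Suppose $\operatorname{diam}p(T_M)=\theta<\delta$. A path in $T_M$ contains at most one $\delta$-stop, so $\operatorname{var}_\delta p$ increases by at most $2\theta$ along it.

Conversely, suppose $\operatorname{var}_\delta p$ increases by less than $\delta$ on $T_M$. Let $s$ be the last stop $\le b_M$. For $t\in T_M$ we have
$$d(p(s),p(t))\le\operatorname{var}_\delta p(t)-\operatorname{var}_\delta p(s)<2\delta.\qquad∎$$

### Schemes

A *scheme* on $X$ is a tree with clopen sets $C_s$ and points $x(s)\in C_s$ satisfying the following conditions.

- The set at the root is $X$, and the sets at the children of $s$ partition $C_s$.
- Each node $t$ carries a finite list of points, its *positions*, ending with $x(t)$.
- If the parent of $t$ has depth $n$, then each $V_j$, $j\le n$, that meets $C_t$ contains all positions of $t$.

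The last condition gives:

> $(*)$ If points $z_t\in C_t$ converge to $z$ on a comb, then the positions of the nodes of that comb converge to $z$.

For $I=\{0\}$ or $I=\omega$, let $Q_I$ be the set of finitely supported vectors $(q_k)_{k\in I}$ of nonnegative rationals. Let $M_I$ be the set of sequences $((q^n,j^n))_n\in(Q_I\times\omega)^\omega$ for which every sum $f_k=\sum_nq^n_k$ is finite. Give $M_I$ the topology generated by the discrete coordinates and the functions $f_k$.

**Proposition 3.2.** *Suppose a scheme on $X$ carries nondecreasing real functions $F_k$, $k\in I$, such that:*

*(a) on every comb, $x$ converges in $X$ if and only if all the $F_k$ converge;*

*(b) for each node $s$ of depth $n$ and each $q\in Q_I$, infinitely many children $t$ of $s$ satisfy*
$$|F_k(t)-F_k(s)-q_k|\le2^{1-n}\qquad(k\in I,\ k\le n).$$

*Then $X\approx M_I$.*

*Proof.* Give each child of $s$ a weight $q\in Q_I$ satisfying the inequality in (b), in such a way that every weight occurs infinitely often. To do so, first reserve disjoint infinite sets of children, one for each $q$. For the remaining children, round the increments of the $F_k$.

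The weighted tree is now isomorphic to $(Q_I\times\omega)^{<\omega}$. Let $f_k(t)$ be the sum of the $k$-th coordinates of the weights up to $t$. The difference $f_k-F_k$ converges on every comb, so (a) holds for the $f_k$.

Let $h(z)$ be the branch whose sets contain $z$. By $(*)$, $x$ converges to $z$ along $h(z)$. So $h$ is injective and, by (a), takes values in $M_I$. If $b\in M_I$, then $x$ converges along $b$, and the limit lies in every $C_{b_n}$. Thus $h:X\to M_I$ is a bijection.

Suppose $z_m\to z$, and fix $k$. The branches $h(z_m)$ converge coordinatewise to $h(z)$. Choose $s_m$ on $h(z_m)$, of depth at least $m$, with $f_k(s_m)>f_k(h(z_m))-1/m$. The branch $h(z)$ and the nodes $s_m$ generate a comb. By $(*)$, $x$ converges on it, and therefore so does $f_k$. Hence $f_k(h(z_m))\to f_k(h(z))$, and $h$ is continuous.

Suppose $h(z_m)\to h(z)$. Choose $s_m$ on $h(z_m)$, of depth at least $m$, with $\rho(x(s_m),z_m)<1/m$. By monotonicity, every $f_k$ converges on the resulting comb. So $x$ converges on it, and $z_m\to z$. ∎

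### Splitting a node

Both of our constructions use the following procedure, in a space $X$ that is nowhere locally compact.

Given a node $s$ and a neighbourhood $U$ of $x(s)$, choose an infinite set $Z\subset U\cap C_s$ that is closed and discrete in $X$. Label its points by elements of $Q_I$, using each label infinitely often. Partition $C_s$ by Lemma 2.3(b).

For each $p\in Z$ we shall create a *driven child* $t$. Its first position is $p$, and $C_t$ is a clopen subset of the member containing $p$. The union of these sets $C_t$ is clopen, since they lie in different members of a clopen partition.

Partition the rest of $C_s$ by Lemma 2.3(a). Each resulting pair $p\in D\subset N(p)$ gives a *free child* $t$, with $x(t)=p$ and $C_t=D$.

## 4. Moving inside a cohesive set

From now on $G$ is an AZD Polish group that is not zero-dimensional. Being totally disconnected, $G$ is then nowhere locally compact.

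Let $|g|$ be the distance from $1$ to $g$ in a compatible left-invariant metric. Put
$$d_L(g,h)=|g^{-1}h|,\qquad d_R(g,h)=|gh^{-1}|,\qquad\rho=\max(d_L,d_R).$$
The metric $\rho$ is complete [1, §1.2], although $d_L$ need not be. Inversion interchanges $d_L$ and $d_R$.

A product of two $d_L$-Cauchy functions is $d_L$-Cauchy, and likewise for $d_R$. To see this, fix a sufficiently late value $h_0$ of the second function and use
$$(g'h')^{-1}gh=(h'^{-1}h_0)\cdot h_0^{-1}(g'^{-1}g)h_0\cdot(h_0^{-1}h).$$

Call a nonempty set $K\subset G$ *$\varepsilon$-cohesive* if $K\cap C$ has $d_L$-diameter greater than $\varepsilon$ for every clopen $C\subset G$ meeting $K$. Call it *uniformly cohesive* if this holds for some $\varepsilon>0$. This is a uniform version of the cohesion of [7]. It passes from $K$ to $[K]$ and to left translates of $K$.

Every subgroup that is not zero-dimensional is uniformly cohesive. Otherwise it has nonempty relatively clopen sets of arbitrarily small diameter, and their translates form a base.

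The classification depends on the following condition.

> **(S)** Every neighbourhood of $1$ contains a uniformly cohesive set.

A *motor* in $K$ is a rule for answering successive requests. It starts at $k_0=1$. The $n$-th request consists of a duration $\tau_n\ge0$ and a clopen set $C_n\ni k_{n-1}$. The answer is a point $k_n\in K\cap C_n$, depending only on the requests so far. The *time* is the sum of the durations so far.

**Lemma 4.1.** *Let $K\ni1$ be a $2\varepsilon$-cohesive C-set. There is a motor in $K$ with the following properties.*

*(M1) If $\tau_n=0$, then $k_n=k_{n-1}$. If $\tau_n\ge1$, then $d_L(k_{n-1},k_n)\ge\varepsilon$.*

*(M2) If $\sum\tau_n=\infty$, then every tail of $(k_n)$ contains two points at $d_L$-distance at least $\varepsilon$.*

*(M3) Suppose $\sum\tau_n=\lambda<\infty$ and $\eta>0$. There are $N$ and $\lambda'>\lambda$ such that the answers given before time $\lambda'$, in all possible continuations of the first $N$ requests, form a set of $\rho$-diameter at most $\eta$.*

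*Proof.* The motor keeps a finite stack of *tasks* $(\Gamma_j,\beta_j)$ at levels $j=0,\dots,l$. Each task consists of a target and a deadline. At the current point $k$ and time $t$ we maintain
$$k\in[\Gamma_l]\subset\dots\subset[\Gamma_0]\subset K,\qquad t<\beta_l<\dots<\beta_0 .$$

A new task is *pushed* onto the stack as follows.

- At level $0$, take $\Gamma_0=\{z\in K:d_L(k,z)\ge\varepsilon\}$ and $\beta_0=t+1$. Cohesion gives $k\in[\Gamma_0]$.
- At level $j\ge1$, take $\beta_j=(t+\beta_{j-1})/2$. If $k\in\Gamma_{j-1}$, take $\Gamma_j=\{k\}$. Otherwise let $\Gamma_j$ be the set $A$ that Lemma 2.2 provides for $k$, using a fixed rank for the pair $(\Gamma_{j-1},2^{-j})$.

Thus $[\Gamma_j]$ has $\rho$-diameter at most $2^{-j}$ for $j\ge1$.

Push one task at the start. On a request $(\tau,C)$, advance the time by $\tau$ and act as follows.

- If $\tau\ge1$, move to a point of $K\cap C$ at $d_L$-distance at least $\varepsilon$ from $k$, and erase the stack.
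- If $\tau<1$ and no deadline has been reached, stay at $k$.
- Otherwise let $j$ be the least level whose deadline has been reached. *Complete* that task by moving to a point of $\Gamma_j\cap C$, staying at $k$ if $k\in\Gamma_j$. Such a point exists because $k\in[\Gamma_j]$. Erase all levels $\ge j$.

In every case, then push one task.

Property (M1) is clear. If $\sum\tau_n=\infty$, then either infinitely many durations are at least $1$, or infinitely many level $0$ tasks are created and completed. This gives (M2).

For (M3), we take $N$ so large that the time exceeds $\lambda-\frac12$, and we take $\lambda'<\lambda+\frac12$. Then no duration in a continuation reaches $1$ before time $\lambda'$.

Say that a level *settles* if, along the given infinite sequence, some task at that level is never erased. Level $0$ settles, since each of its tasks lasts for at least one unit of time.

Suppose all levels settle. Their final deadlines satisfy $\beta_j>\beta_{j+1}\ge\lambda$. Once level $j$ has settled, every continuation stays in $[\Gamma_j]$ before time $\beta_j$. Taking $j$ large proves (M3).

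Otherwise let $j\ge1$ be the first level that does not settle. After the lower levels have settled, level $j$ is completed infinitely often. Each new level $j$ task is created at the point where its predecessor was completed. The ranks of these points strictly decrease until one of them, say $z$, lies in $\Gamma_{j-1}$. Take $N$ beyond this moment.

In any continuation, all targets at levels $\ge j$ now equal $\{z\}$, and the motor stays at $z$, until the deadline $\beta_{j-1}$ is reached. Moreover $\beta_{j-1}=\lambda$. Indeed, if $\beta_{j-1}>\lambda$, a late level $j$ deadline would exceed $\lambda$, and level $j$ would settle.

If a continuation reaches time $\lambda$ without reaching the deadline of a level below $j-1$, it completes task $j-1$ without moving. Put $c=1$ if $j=1$, and $c=(\beta_{j-2}-\lambda)/2$ otherwise. Fix $L\geq1$ and require $\lambda'\le\lambda+2^{-L}c$.

The next $L+1$ tasks pushed have deadlines at least $\lambda+c,\ \lambda+c/2,\ \dots,\ \lambda+2^{-L}c$. None of these is reached before time $\lambda'$. So the motor stays at $z$ until all these tasks have been pushed. Afterwards it stays in a set that contains $z$ and has diameter at most $2^{-L}$. Taking $L$ large proves (M3). ∎

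## 5. Groups satisfying (S)

**Proposition 5.1.** *If $G$ satisfies (S), then $G\approx M_\omega$.*

We shall write $x=a\,k_0k_1k_2\cdots$, where the $k_i$ are motors in smaller and smaller sets and $a$ absorbs all other moves. There are two difficulties. Changes in $a$ can cancel the motion of a motor, so each motor accelerates until $x$ actually moves. Also, an infinite product of small elements need not converge in $G$, so the choice of running motors depends on the location of $x$.

### 5.1. Construction

By (S) and almost zero-dimensionality, there are arbitrarily small uniformly cohesive C-sets containing $1$. Recursively choose C-sets $K_i\ni1$ and numbers $r_i,\delta_i>0$ such that
$$K_i\text{ is }10\delta_i\text{-cohesive},\qquad |k|\le r_i\ \text{ for }k\in K_i,\qquad r_{i+1}\le\delta_i/2 .$$
Necessarily $\delta_i\le r_i/5$. So both sequences decrease to $0$, and finite products of elements $k_j\in K_j$ satisfy
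$$|k_ik_{i+1}\cdots|\le2r_i,\qquad|k_{i+1}k_{i+2}\cdots|\le\delta_i.\tag{2}$$
Fix a motor in each $K_i$, with $\varepsilon=5\delta_i$.

Each node $s$ will carry:

- an element $a(s)\in G$;
- the current points $k_i(s)$ of the motors, all but finitely many equal to $1$;
- the current times $\lambda_i(s)$ of the motors;
- numbers $u_i(s)\ge0$.

Put
$$\gamma=k_0k_1k_2\cdots,\qquad x=a\gamma,\qquad w_i=\sum_{j\le i}u_j+\sum_{j<i}\lambda_j .$$
At the root, all group elements are $1$ and all numbers are $0$.

An *$i$-stop* means a $\delta_i$-stop of $x$ for the metric $\rho$. Let $\pi_i(s)$ be the last $i$-stop $\le s$, and put
$$\sigma_i(s)=\lambda_i(s)-\lambda_i(\pi_i(s)).$$
Set $\alpha_{-1}(s)=-1$. Let $\alpha_n(s)$ be the least $\alpha>\alpha_{n-1}(s)$ such that, with $v=x(\pi_n(s))$,
$$|g|\le4r_\alpha\ \Longrightarrow\ |vgv^{-1}|\le\delta_n/2.\tag{3}$$
Note that $\alpha_n(s)\ge n$, and that $\alpha_n(s)$ depends only on $\pi_0(s),\dots,\pi_n(s)$.

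Let $\nu_n=\operatorname{var}_{\delta_n}a$, taken in the metric $d_R$. Let $\mu_n$ be the function (1) formed from the $n$-stops and
$$e(s,t)=\big|x(s)^{-1}a(t)a(s)^{-1}x(s)\big|.$$
Finally, put
$$F_{2n}=u_{2n}+\mu_n,\qquad F_{2n+1}=u_{2n+1}+\nu_n .$$

Let $s$ have depth $n$. Call the indices $\alpha_0(s),\dots,\alpha_n(s)$ *active at $s$*. Given $q\in Q_\omega$, a clopen set $D\subset C_s$ and a point $p\in D$, form a child $t$ as follows.

1. Put $a(t)=p\gamma(s)^{-1}$ and $u_i(t)=u_i(s)+q_i$. The first position is $p$. If necessary, shrink $D$ to be $n$-adapted to $p$.
2. Define durations recursively. Put $\tau_i=0$ for inactive $i$, and for active $i$ put
$$\tau_i=2^{\,i+\sigma_i(s)}\Big(\sum_{j\le i}q_j+\sum_{j<i}\tau_j\Big).$$
3. Send each inactive motor the request $(0,G)$. Treat the active motors in increasing order. When motor $i$ is treated, write the current position as $Lk_iR$, where $L$ and $R$ are the products of the factors to its left and right. Send it the request $(\tau_i,L^{-1}DR^{-1})$. Its answer $k_i'$ gives a new position $Lk_i'R\in D$. If necessary, shrink $D$ to be $n$-adapted to this position.
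4. Let $C_t$ be the final set $D$. The last position is $x(t)$.

For $i$ active at $s$, we have
$$\lambda_i(t)-\lambda_i(s)=2^{\,i+\sigma_i(s)}\big(w_i(t)-w_i(s)\big).\tag{4}$$

The increments of $\mu_k$ and $\nu_k$ from $s$ to $t$ depend only on $p$. They are continuous in $p$ and vanish at $p=x(s)$. Choose a neighbourhood $U$ of $x(s)$ on which they are at most $2^{-n}$ for all $k\le n$.

Split $s$ as in Section 3, using $U$. For a driven child, apply the steps above with $q$ equal to its label. For free children, take $N(p)$ to be $n$-adapted to $p$ and use $q=0$. In that case no motor moves and $D$ is unchanged.

This defines a scheme satisfying Proposition 3.2(b). It remains to verify (a). Fix a comb $T$ with branch $b$. By (M3), completeness of $\rho$, and (2):

> $(**)$ If $\lambda_i$ converges on $T$, then so does $k_i$. If all the $\lambda_i$ converge on $T$, then $\gamma$ is $d_L$-Cauchy on $T$.

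### 5.2. If $x$ converges on $T$, then so does every $F_k$

By $(*)$, the positions converge too. The set $x(T)$ has compact closure. Hence conjugations by its elements, and by their inverses, are equicontinuous at $1$. By induction on $n$, each $\alpha_n$ is therefore bounded on $T$.

We first show that $w_i$ converges. Fix $n\ge i$, and let $A$ bound $\alpha_n$ on $T$. Choose $M\ge n$ such that the positions of the nodes of $T_M$ form a set of $\rho$-diameter less than $\delta_A$.

Consider a path in $T_M$. For each $j\le A$, it contains at most one $j$-stop. Its steps $s\to t$ therefore fall into at most $n+2$ consecutive blocks on which $\alpha=\alpha_n(s)$ is constant. Cutting each block at most once more gives at most $2(n+2)$ blocks on which $\pi_\alpha(s)$ is also constant.

In such a block, every duration $\tau_\alpha$ is less than $1$. Otherwise (M1) and (2) would give two consecutive positions at $d_L$-distance at least $5\delta_\alpha-2\delta_\alpha>\delta_A$.

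By (4), the increment of $w_\alpha$ in one step of the block is
$$2^{-\alpha}\,2^{-\sigma}\tau\ \le\ 2^{1-\alpha}\int_\sigma^{\sigma+\tau}2^{-y}\,dy,\qquad\text{where }\sigma=\sigma_\alpha(s),\ \tau=\tau_\alpha .$$
Within a block, the intervals $[\sigma,\sigma+\tau]$ do not overlap. So $w_\alpha$ increases by at most $3\cdot2^{-n}$ on the block.

Since $w_\alpha-w_i$ is nondecreasing, $w_i$ increases by at most $6(n+2)2^{-n}$ along the whole path. As $n$ is arbitrary, $w_i$ converges on $T$.

It follows that all $u_i$ and all $\lambda_i$ converge. By $(**)$, $\gamma^{-1}$ is $d_R$-Cauchy, and hence so is $a=x\gamma^{-1}$. By Lemma 3.1, every $\nu_n$ converges.

Finally, fix $n$ and $\theta>0$. For large $M$, a path in $T_M$ contains at most one $n$-stop, and
$$|v^{-1}a(t')a(t)^{-1}v|\le\theta\qquad(t,t'\in T_M,\ v\in x(T)).$$
Hence $|e(s,t')-e(s,t)|\le\theta$ for $s\in T$ and $t,t'\in T_M$. So $\mu_n$ increases by at most $2\theta$ along any path in $T_M$. Thus $\mu_n$ converges, and so does every $F_k$.

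### 5.3. If every $F_k$ converges on $T$, then so does $x$

Now all $u_n$, $\mu_n$ and $\nu_n$ converge on $T$. By Lemma 3.1, $a$ is $d_R$-Cauchy on $T$.

**Step 1: every $\lambda_i$ converges on $T$.** Assume this for all smaller indices. Then $w_i$ converges, and by $(**)$ the function $L=ak_0\cdots k_{i-1}$ is $d_R$-Cauchy.

We first bound $\lambda_i$ on $b$. Call a step $s\to t$ of $b$ *slow* if $\sigma_i(s)\le1$. By (4), slow steps increase $\lambda_i$ by at most $2^{i+1}$ times the increase of $w_i$. Their total contribution is therefore finite.

If a period between consecutive $i$-stops contains a step that is not slow, then its slow steps contribute more than $1$. So only finitely many periods contain such a step. If $b$ has infinitely many $i$-stops, this shows that $\lambda_i$ is bounded on $b$.

If instead $b$ has a last $i$-stop, let $v$ be the value of $x$ there. At all later nodes of $b$, write $x=Lk_iR$. Then
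$$d_L(L^{-1}v,\,k_i)=|v^{-1}xR^{-1}|<2\delta_i .$$
The function $L^{-1}v$ is $d_L$-Cauchy. So some tail of $k_i$ along $b$ has $d_L$-diameter less than $5\delta_i$. By (M2), $\lambda_i$ is again bounded on $b$.

Let $\Lambda$ be such a bound, and let $0<\theta<2^{-i-\Lambda-1}$. Choose $M$ so that $w_i$ increases by at most $\theta$ along paths in $T_M$. Since $\sigma_i\le\lambda_i$, induction along a path from $b_M$, using (4), shows that $\lambda_i$ stays below $\Lambda+1$ and increases by at most $2^{i+\Lambda+1}\theta$. Thus $\lambda_i$ converges on $T$.

By $(**)$, every $k_i$ converges on $T$, and $\gamma$ is $d_L$-Cauchy on $T$.

**Step 2: for every $n$, the branch $b$ has only finitely many $n$-stops.** Suppose $n$ is the least counterexample. Then $\alpha_0,\dots,\alpha_{n-1}$ are eventually constant on $b$. Let $\beta$ be the eventual value of $\alpha_{n-1}$. The function $L=ak_0\cdots k_\beta$ is $d_R$-Cauchy. (If $n=0$, then $L=a$.)

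Let $s<t$ be consecutive $n$-stops far along $b$. From
$$x(t)=a(t)a(s)^{-1}\cdot x(s)\cdot\gamma(s)^{-1}\gamma(t)\tag{5}$$
we obtain
$$d_L(x(s),x(t))\le e(s,t)+d_L(\gamma(s),\gamma(t)).$$
The right side tends to $0$, because $e(s,t)\le\mu_n(t)-\mu_n(s)$.

At the nodes $s'$ with $s\le s'<t$, the index $\alpha_n(s')$ has a constant value $\alpha$. So no motor with index strictly between $\beta$ and $\alpha$ moves between $s$ and $t$. With $R=k_\alpha k_{\alpha+1}\cdots$, this gives
$$x(t)x(s)^{-1}=L(t)L(s)^{-1}\cdot x(s)\big(R(s)^{-1}R(t)\big)x(s)^{-1}.$$
By (2) and (3),
$$d_R(x(s),x(t))\le d_R(L(s),L(t))+\delta_n/2 .$$
Thus $\rho(x(s),x(t))<\delta_n$ when $s$ is sufficiently late. This contradicts the definition of an $n$-stop.

**Step 3: conclusion.** By Step 2, $x$ is $\rho$-Cauchy along $b$, so it converges along $b$ to some $z\in G$. For $t\in T$, apply (5) with $s$ the last node of $b$ satisfying $s\le t$. As $t$ runs through $T$, the three factors converge to $1$, $z$ and $1$. Hence $x$ converges on $T$.

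Both conditions of Proposition 3.2 hold, which proves Proposition 5.1. ∎

## 6. Groups not satisfying (S)

This case is close to the characterization of $\mathfrak E_c$ in [6]. We give a direct proof.

**Proposition 6.1.** *If $G$ does not satisfy (S), then $G\approx M_{\{0\}}$.*

*Proof.* The group $G$ itself is uniformly cohesive. So we can choose $r>0$ such that:

- every nonempty clopen set has $\rho$-diameter greater than $r$;
- no set of $d_L$-diameter at most $r$ is uniformly cohesive.

Let $A\ne\varnothing$ have $\rho$-diameter at most $r$, and let $\varepsilon>0$. There is a clopen $C_1$ such that $A\cap C_1$ is nonempty and has $d_L$-diameter at most $\varepsilon$. Applying the same fact to $(A\cap C_1)^{-1}$ gives a clopen $C$ such that $A\cap C$ is nonempty and has $\rho$-diameter at most $\varepsilon$.

Let $O_0,O_1,\dots$ be the $\rho$-balls of radius $r/2$ about the points of a countable dense set. For each $i$ and $j$, exhaust $O_j$ by transfinitely removing such pieces $A\cap C$, with $\varepsilon=2^{-i}$. Let $o_{ij}(p)$ be the stage at which $p$ is removed. The level sets of $o_{ij}$ have diameter at most $2^{-i}$. Each $p\in O_j$ has a clopen neighbourhood $D$ such that
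$$o_{ij}\le o_{ij}(p)\quad\text{on }D\cap O_j.\tag{6}$$

Call $D$ *$n$-good for $p$* if it is $n$-adapted to $p$ and satisfies (6) for all $i,j\le n$ with $p\in O_j$.

We build a scheme in which, when forming a child of a node of depth $n$, each position is chosen in the current clopen set. That set is then shrunk to be $n$-good for the position.

The successive positions along a branch then have the following property.

> $(\dagger)$ If they eventually lie in a ball of radius $r/8$, then they converge.

Indeed, they eventually lie in one $O_j$. For each $i$, their $o_{ij}$-values are eventually nonincreasing, hence eventually constant. So the positions form a $\rho$-Cauchy sequence.

Put $\delta_m=2^{-m}r/8$. For a finite sequence of points, define
$$F=\operatorname{var}_{\delta_0}+\sum_{m\ge1}2^{-m}\arctan\operatorname{var}_{\delta_m},$$
with variations taken in $\rho$. Appending a point at distance $\theta$ from the last one increases $F$ by at most $2\theta$. Let $F_0(t)$ be the value of $F$ on the sequence of all positions up to and including those of $t$.

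Start with the position $1$ at the root. Split a node $s$ of depth $n$ using the ball $U$ of radius $2^{-n}$ about $x(s)$. For free children, take $N(p)$ to be $n$-good for $p$.

For a driven child with label $q$, begin at its first position. We claim that we can keep appending positions, in steps of length at most $2^{-n}$, so that $F\to\infty$.

If $y$ is the current position, then $y\in[\Gamma]$ for $\Gamma=\{z:\rho(y,z)\ge r/2\}$. By Lemma 2.2, from any point of $[\Gamma]\setminus\Gamma$ we can step to a point of smaller rank, within distance $2^{-n}$ and inside the current clopen set. So we reach $\Gamma$ in finitely many steps. Each such trip contains a $\delta_0$-stop, and repeating the trips proves the claim.

End the list as soon as $F$ exceeds $F_0(s)$ by at least $q$. The overshoot is at most $2^{1-n}$, so Proposition 3.2(b) holds.

To check (a), let $T$ be a comb. Replace each node by its list of positions to obtain a comb $T'$. If $x$ converges on $T$, then the positions converge on $T'$ by $(*)$. By Lemma 3.1, $F_0$ converges on $T$.

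Conversely, suppose $F_0$ converges on $T$. By monotonicity, $F$ and each of its summands converge on $T'$. In particular, the branch has only finitely many $\delta_0$-stops. By $(\dagger)$ its positions converge, so every $\operatorname{var}_{\delta_m}$ is bounded on the branch.

Thus $\arctan\operatorname{var}_{\delta_m}$ converges on $T'$ to a number less than $\pi/2$. So every $\operatorname{var}_{\delta_m}$ converges on $T'$. By Lemma 3.1 and completeness, $x$ converges on $T$. Proposition 3.2 now applies. ∎

## 7. Proofs of the main results

**Proof of Theorem A.** The zero-dimensional case is classical. A nondiscrete zero-dimensional Polish group is homeomorphic to $2^\omega$ or $\omega\times2^\omega$ if it is locally compact, by Brouwer's theorem. Otherwise it is homeomorphic to $\omega^\omega$, by the Alexandrov–Urysohn theorem.

By Propositions 5.1 and 6.1, every other AZD Polish group is homeomorphic to $M_\omega$ or $M_{\{0\}}$. It remains to identify these two spaces.

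The Polish group
$$E=\{x\in\ell^2:nx_n\in\mathbb Z\text{ for all }n\geq1\}$$
is nondiscrete, weakly closed and line-free, so $E\approx\mathfrak E_c$ by [10]. Every neighbourhood of the identity in the AZD group $E^\omega$ contains a subgroup topologically isomorphic to $E$. Hence $E^\omega$ satisfies (S), and $M_\omega\approx\mathfrak E_c^\omega$.

Since $\mathfrak E_c\not\approx\mathfrak E_c^\omega$ by [8], the group $E$ does not satisfy (S). Hence $M_{\{0\}}\approx\mathfrak E_c$.

The last assertion follows because $\mathfrak E_c^\omega$ contains arbitrarily small closed copies of $\mathfrak E_c$, whereas by [8] the space $\mathfrak E_c$ does not contain arbitrarily small nonempty closed nowhere zero-dimensional sets. ∎

The proof also gives a convenient criterion.

**Corollary 7.1.** *Let $G$ be an AZD Polish group in which every neighbourhood of the identity contains a subgroup that is not zero-dimensional. Then $G\approx\mathfrak E_c^\omega$.*

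**Proof of Theorem B.** The group $\mathcal H(X)$ is Polish. It is AZD by the argument of Oversteegen and Tymchatyn [13], which we recall. The argument uses only that $\dim X=n$ and that every nonempty open subset of $X$ contains an $n$-sphere.

Let $S\subset X$ be an $n$-sphere and let $F\subset X$ be closed. Suppose $h_0(S)\not\subset F$. There is a map $h_0(S)\cup F\to S^n$ that is constant on $F$ and essential on $h_0(S)$. Since $\dim X=n$, it extends to a map $\varphi:X\to S^n$. The set of all $h$ for which $\varphi h|_S$ is essential is clopen, contains $h_0$, and misses $\{h:h(S)\subset F\}$. So the latter is a C-set.

Intersecting over all $n$-spheres in an open set $O$ shows that $\{h:h(\overline O)\subset F\}$ is a C-set. Finite intersections of such sets include a neighbourhood basis at the identity. Thus $\mathcal H(X)$ is AZD.

We now quote one known fact. For each $X$ in the statement and each nonempty open $O\subset X$, the subgroup $\mathcal H_O(X)$ of homeomorphisms that are the identity outside $O$ is not zero-dimensional. This comes from Dijkstra's embeddings of $\mathfrak E_c$ [3]; see also [7, Chapter 10] for Menger manifolds and [9] for carpets.

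If $O$ has small diameter, then $\mathcal H_O(X)$ lies in a small neighbourhood of the identity. Corollary 7.1 gives $\mathcal H(X)\approx\mathfrak E_c^\omega$. ∎

**Proof of Corollary C.** By Solecki [14], the Polish group topology of a Polishable ideal is given by a metric $\varphi(A\mathbin{\triangle}B)$, where $\varphi$ is a lower semicontinuous submeasure. Closed balls are closed in the zero-dimensional topology inherited from $2^\omega$, which is coarser. So they are C-sets, and Theorem A applies. ∎
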